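\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Div}{div}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
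\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{setup}[subsubsection]{Setup}
\newtheorem{example}[subsubsection]{Example}

\title[On the localization of test ideals]{On the localization of test ideals in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the big test ideal defined by the absolute integral closure in mixed characteristic commutes with localization and with regular base change, for all excellent normal rings that are $F$-finite modulo $p$. No $\mathbb{Q}$-Gorenstein or finite type hypothesis is needed. It follows that strong $+$-regularity, the form of the splinter condition that allows small perturbations, is an open condition which ascends along regular maps. We also show that the test ideal is the sum of the test ideals of all log $\mathbb{Q}$-Gorenstein pairs. We end with a finitely generated $\mathbb{Z}$-algebra whose splinter locus is not open.
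\end{abstract}

\maketitle

\section{Introduction}

A Noetherian domain $R$ is a \emph{splinter} exactly when the map from $R$ to its absolute integral closure $R^+$ is pure. Datta and Tucker \cite{DT19} showed that this condition ascends along essentially \'etale maps. They asked whether it ascends along all regular maps, and whether it defines an open locus for excellent rings. In prime characteristic, ascent was proved by Lyu \cite{Lyu22}, and openness for $F$-finite rings by Datta and Tucker \cite{DT21}; see \cite{Die26} for birational variants. The model for such statements is strong $F$-regularity, whose openness reflects the theorem of Lyubeznik and Smith that the big test ideal of an $F$-finite ring commutes with localization \cite{LS01}.

This paper proves the mixed characteristic counterpart of that theorem. Let $D$ be a complete normal local domain of mixed characteristic $(0,p)$, and let $E$ be the injective hull of its residue field. Following Heitmann's extended plus closure \cite{Hei01}, put
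\[
0^*_E \coloneqq \{\eta\in E : \text{for some } c\neq 0,\ c^{\eps}\otimes\eta=0 \text{ in } D^+\otimes_D E \text{ for all } \eps\in\mathbb{Q}_{>0}\}.
\]
The \emph{test ideal} of $D$ is $\tau(D)\coloneqq\Ann_D(0^*_E)$. We call $D$ \emph{strongly $+$-regular} if $\tau(D)=D$. This says that for every $c\neq0$, the linear map $D\to D^+$ sending $1$ to $c^\eps$ is pure when $\eps$ is small. In characteristic $p$, with the perfection in place of $D^+$, the same definitions give the big test ideal and strong $F$-regularity. Here is our main result.

\begin{mainthm}\label{thmA}
Let $R$ be a Noetherian normal $G$-ring (for instance, an excellent normal ring) in which $p$ is a nonzerodivisor, and suppose $R/pR$ is $F$-finite. Then there is an ideal $\tau$ of the $p$-adic completion of $R$ such that
\[
\tau\cdot\widehat{R_P}=\tau(\widehat{R_P})\qquad\text{for every prime $P$ containing $p$.}
\]
In particular:
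\begin{enumerate}
\item If $R$ is complete local, then $\tau(R)\widehat{R_P}=\tau(\widehat{R_P})$ for every prime $P$ containing $p$.
\item The primes $P$ for which $\widehat{R_P}$ is strongly $+$-regular form an open subset of $V(p)$.
\end{enumerate}
\end{mainthm}

\noindent The hypotheses hold for all normal domains of characteristic $0$ that are essentially of finite type over $\mathbb{Z}$, or over a complete local ring with $F$-finite residue field of characteristic $p$.

Localization has been a basic difficulty for mixed characteristic test ideals since Ma and Schwede defined them for log $\mathbb{Q}$-Gorenstein pairs on complete local rings \cite{MS21}; see \cite{MST+22,HLS24} for partial results. The closest earlier theorem is due to Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{BMP+24}. Using the $p$-adic Riemann--Hilbert functor, they proved localization for the perturbed test ideals of log $\mathbb{Q}$-Gorenstein pairs of finite type over a discrete valuation ring. Theorem~\ref{thmA} requires neither of these two hypotheses. For example, it applies to the complete local rings on which the theory was first defined. Unlike \cite{BMP+24}, we do not identify the ideal after inverting $p$.

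The same method shows that test ideals commute with regular base change.

\begin{mainthm}\label{thmB}
Let $D\to D'$ be a flat local map of complete Noetherian local rings with geometrically regular closed fiber. Suppose $D$ is a normal domain of mixed characteristic with $F$-finite residue field. Then $D'$ is normal and $\tau(D')=\tau(D)D'$.
\end{mainthm}

\noindent Under the $F$-finiteness hypothesis, Theorems~\ref{thmA} and~\ref{thmB} answer both questions of \cite{DT19} for strong $+$-regularity in mixed characteristic. For the unperturbed splinter condition we prove less. The openness question, as it was posed, has a negative answer over $\mathbb{Z}$ (Example~\ref{ex:Z}). Over $\mathbb{Z}_{(p)}$ we show that strongly $+$-regular points are interior to the splinter locus (Corollary~\ref{cor:splinter}), but we do not decide whether the whole splinter locus is open.

\subsection{Structure of the proof of Theorem~\ref{thmA}}
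We first treat the test ideals $\tau(D,\Delta)$ of log $\mathbb{Q}$-Gorenstein pairs (Definition~\ref{def:pairs}), and then reduce to them. The reduction is the analogue of a theorem of Schwede in prime characteristic \cite{Sch11}.

\begin{mainthm}\label{thmC}
Let $D$ be a complete normal local domain of mixed characteristic with $F$-finite residue field. Then
\[
\tau(D)=\sum_{\Delta}\tau(D,\Delta),
\]
where $\Delta$ runs over the effective $\mathbb{Q}$-divisors such that $K_D+\Delta$ is $\mathbb{Q}$-Cartier. Moreover, the formation of each $\tau(D,\Delta)$ commutes with the maps $D\to\widehat{D_P}$ for $p\in P$, and with the maps $D\to D'$ of Theorem~\ref{thmB}.
\end{mainthm}

Suppose $R$ is finite over a suitable regular ring $A$, and let $A_\infty$ be a standard perfectoid cover of $A$. As in \cite{MST+22,CLM+22}, we compute closures in the perfectoidization $S_\infty$ of $S\otimes_AA_\infty$, where $S$ is a finite extension of $R$. By almost purity \cite{BS22}, $S_\infty/p^n$ is almost finite projective over $A_\infty/p^n$, which in turn is free over $A/p^n$. Taking coordinates of linear forms on $S_\infty/p^n$ therefore produces an ideal of $R$ without reference to any prime. This imitates the Frobenius roots of \cite{BMS08,Kat08}, and it settles the case of pairs.

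When $R$ is not $\mathbb{Q}$-Gorenstein, these linear forms only provide maps $\omega_R\to D^+/p^n$, and such maps need not lift. The key point is Proposition~\ref{prop:lifting}. After an arbitrarily small perturbation and a controlled loss of $p$-adic precision, every such map is a linear combination of roots of pluri-anticanonical sections on $R$. Its proof uses Heitmann's Brian\c{c}on--Skoda theorem for plus closure.

\subsection{Outline of the paper}
Section~\ref{sec:properties} contains the definitions, the results we quote, and their consequences over a Noether normalization. The main theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:questions} gives the example over $\mathbb{Z}$ and lists what remains to be done.

\subsection{Conventions}
Rings are commutative, and $p$ is a fixed prime. Complete local rings are Noetherian, and mixed characteristic means $(0,p)$. The letters $\eps,\delta$ denote positive rational numbers. For $c$ in an absolutely integrally closed domain, $c^\eps$ denotes any choice of this power; two choices differ by a root of unity. We write $M/p^n$ for $M/p^nM$.

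\section{Properties of test ideals}\label{sec:properties}

\subsection{Basic properties}
Let $(D,\fm)$ be a complete normal local domain of mixed characteristic and dimension $d$, and let $E=E_D$ be the injective hull of $D/\fm$.

\begin{definition}
An element $\xi$ of a $D^+$-module is \emph{negligible} if there is a nonzero $c\in D^+$ such that $c^\eps\xi=0$ for all $\eps$.
\end{definition}

Negligible elements form a submodule, and $D^+$-linear maps preserve them. One may take $c\in D$, because each nonzero element of $D^+$ divides a nonzero element of $D$. Thus $0^*_E$ consists of those $\eta$ for which $1\otimes\eta\in D^+\otimes_DE$ is negligible.

A linear map $D\to M$ is pure if and only if $E\to M\otimes_DE$ is injective \cite[Lemma~2.1(e)]{HH95}, and injectivity can be tested on the socle. This gives the description of strong $+$-regularity in the introduction. Taking $c=1$ shows that a strongly $+$-regular ring $D$ is a splinter. So is every Noetherian local ring with completion $D$ \cite[Lemma~2.3.1 and Proposition~2.2.8]{DT19}.

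\begin{definition}\label{def:pairs}
Let $\omega_D=D(K_D)\subseteq\Frac(D)$ be a canonical module. Let $\Delta$ be an effective $\mathbb{Q}$-divisor with $m(K_D+\Delta)=\Div(a)$, and put $h=a^{1/m}$. Then $h\omega_D\subseteq D^+$, so multiplication by $h$ induces a map $E=H^d_\fm(\omega_D)\to H^d_\fm(D^+)$. We set
\[
\tau(D,\Delta)\coloneqq\Ann_D\{\eta\in E: h\eta\text{ is negligible}\}.
\]
\end{definition}

Other choices of $\omega_D$, $m$, $a$ and $h$ change this map only by an automorphism of $E$ and a unit of $D^+$, so the ideal is well defined. It is the perturbed form of the test ideal of \cite{MS21}; compare \cite{CLM+22,BMP+24}. For a finite product of rings such as $D$, we define both test ideals factor by factor.

\subsection{Absolute integral closures}
We use two theorems on absolute integral closures.

\begin{theorem}[{\cite[Theorem~5.16 and Corollary~5.17]{Bha20}}]\label{thm:bhatt}
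If $T$ is a complete regular local ring of mixed characteristic, then the $p$-adic completion of $T^+$ is flat over $T$. In particular, $T^+/p^n$ is flat over $T/p^n$ for all $n$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.13]{Hei97}}]\label{thm:heitmann}
Let $I=(x_1,\dots,x_r)$ be an ideal of a Noetherian domain $T$, with $r\ge2$ and $p\in\sqrt{(x_1,x_2)}$. If $t\ge r$ and $z\in T$ is integral over $I^t$, then $z\in I^{t-r+1}T^+$.
\end{theorem}

We also need an elementary lifting statement.

\begin{lemma}\label{lem:AR}
Let $T$ be a Noetherian ring in which $p$ is a nonzerodivisor, and let $M$ be a finite $T$-module. There is an integer $n_0=n_0(T,M)$ such that, for all $k$, every linear map $M\to T/p^{k+n_0}$ agrees modulo $p^k$ with a linear map $M\to T$.
\end{lemma}

\begin{proof}
Choose $n_0$ so that $p^{n_0}$ kills the $p$-power torsion of $\Ext^1_T(M,T)$. The obstruction to lifting a map $M\to T/p^{k+n_0}$ lies in this torsion submodule. Reducing the map modulo $p^k$ multiplies the obstruction by $p^{n_0}$.
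\end{proof}

\subsection{Noether normalizations}
The following notation is in force through Subsection~\ref{subsec:formula}.

\begin{setup}\label{setup}
Let $A$ be a $p$-adically complete Noetherian domain of characteristic $0$ such that $A/p$ is a regular domain with a finite $p$-basis. Let $R$ be a normal domain that is a module-finite extension of $A$.
\end{setup}

Fix $A^+=R^+$, and put $\Gamma=\Aut(A^+/A)$. Let $\omega=\Hom_A(R,A)$, and let $\theta\colon\omega\to A$ be evaluation at $1$. Since $R$ is a reflexive $A$-module, $r\mapsto\theta(r\,\cdot)$ is an isomorphism $R\cong\Hom_A(\omega,A)$. We identify $\omega$ with a fractional ideal $R(K)$ that contains $R$, and put
\begin{gather*}
\fa_m\coloneqq\{a\in R:a\omega^m\subseteq R\}=\Hom_R(\omega^{\otimes m},R),\\
\cH\coloneqq\{h\in A^+\setminus\{0\}:h^m\in\fa_m\text{ for some }m\ge1\}.
\end{gather*}
Each $h\in\cH$ satisfies $h\omega\subseteq A^+$ and defines an effective $\mathbb{Q}$-divisor $\Delta_h=\frac1m\Div(h^m)-K$. Because $\fa_m\fa_{m'}\subseteq\fa_{m+m'}$, the set $\cH$ is closed under products $\prod h_i^{\alpha_i}$ whose exponents are nonnegative rational numbers with sum $1$.

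Lift a $p$-basis of $A/p$ to $t_1,\dots,t_s\in A$, and put
\[
A_e\coloneqq A[X_0,\dots,X_s]/(X_0^{p^e}-p,\ X_1^{p^e}-t_1,\dots,X_s^{p^e}-t_s).
\]
The ring $A_e$ is regular, since $X_0$ is a nonzerodivisor in its Jacobson radical and $A_e/(X_0)=(A/p)^{1/p^e}$. Let $A_\infty$ be the $p$-adic completion of $\bigcup_eA_e$, where the transition maps send $X_i$ to $X_i^p$. Frobenius is an isomorphism $A_\infty/p^{1/p}\to A_\infty/p$, so $A_\infty$ is perfectoid. Moreover, $A_\infty/p^n$ is a free $A/p^n$-module with a monomial basis, and $A_e/p^n$ is a direct summand of it.

\begin{definition}
A complete local $A$-algebra $(A',\fm')$ with $p\in\fm'$ is \emph{admissible} if it is flat over $A$, the rings $A'_e\coloneqq A'\otimes_AA_e$ are regular for all $e\ge0$, and $R'\coloneqq R\otimes_AA'$ is normal.
\end{definition}

Given an admissible $A'$ of dimension $d$, we write
\[
\Omega=(A')^+,\quad V=H^d_{\fm'}(A'),\quad V_n=(0:_Vp^n),\quad W=\omega\otimes_AV,\quad H=\Omega\otimes_{A'}V=H^d_{\fm'}(\Omega).
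\]
Let $B$ be the $p$-adic completion of $\Omega$. It is perfectoid, and $B/p^n=\Omega/p^n$. Fix an $A$-embedding $A^+\subseteq\Omega$, and compatible $p$-power roots of $p,t_1,\dots,t_s$ in $\Omega$. These roots define maps $A'_e\to\Omega$ and $A_\infty\to B$.

The ring $A'_e$ is local, because modulo $p$ it is generated over $A'$ by $p$-power roots. It is therefore a regular local domain with $(A'_e)^+=\Omega$. By Theorem~\ref{thm:bhatt}, $\Omega/p^n$ is flat over $A'_e/p^n$, and hence also over $A'/p^n$ and $A/p^n$.

The ring $R'$ is a finite product of complete normal local domains $D$, each a finite extension of $A'$. Every $\sigma\in\Gamma$ gives an $A'$-algebra map $R'\to\Omega$. This map factors through exactly one $D$ and identifies $\Omega$ with $D^+$. We say that $\sigma$ \emph{selects} $D$. Every factor is selected by some $\sigma$.

We have $\Hom_{A'}(W,V)=\Hom_A(\omega,A')=R'$. Thus $W=\bigoplus_DE_D$ is the Matlis dual of $R'$. In particular, $\eta\in W$ vanishes if and only if $\theta(r\eta)=0$ in $V$ for all $r\in R$. Tensoring $0\to V_k\to V\xrightarrow{p^k}V\to0$ with $\omega$ shows that every $\eta\in W$ killed by $p^k$ lifts to some $\tilde\eta\in\omega\otimes_AV_k$.

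For $h\in\cH$ and $\sigma\in\Gamma$, the $A$-linear map $\omega\to\Omega$, $w\mapsto\sigma(hw)$, induces a map $W\to H$. We denote it by $\eta\mapsto\sigma(h\eta)$. On the summand $E_D$ selected by $\sigma$, it is the map of Definition~\ref{def:pairs} for the pullback of $\Delta_h$. On the other summands it is zero. Matlis duality now gives
\begin{equation}\label{eq:pair}
\tau(R',\Delta_h)\,\eta=0\iff\sigma(h\eta)\text{ is negligible for all }\sigma\in\Gamma.
\end{equation}

\begin{lemma}\label{lem:regular}
Let $A'$ be admissible, let $\zeta\in A_\infty\otimes_AV_n$ be nonzero, and let $c\in\Omega$ be nonzero. Then for all sufficiently small $\delta$, the element $c^\delta\zeta$ of $H$ is not negligible.
\end{lemma}

\begin{proof}
The element $\zeta$ lies in $A_e\otimes_AV_n=A'_e\otimes_{A'}V_n$ for some $e$. Its annihilator $\fb$ is contained in the maximal ideal $\fm_e$ of $A'_e$. By flatness, its annihilator in $\Omega\otimes_{A'}V_n$ is $\fb\Omega$. Flatness also shows that $\Omega\otimes_{A'}V_n$ injects into $\Omega\otimes_{A'}V_{n'}$ for $n'\ge n$, hence into $H$.

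Extend the $\fm_e$-adic order valuation to a real valuation $v$ of $\Omega$. Then $v\ge1$ on $\fb\Omega$. If $\delta v(c)<1$, then for any $c'\neq0$ we have $v(c^\delta c'^{\,\eps})<1$ for small $\eps$. So $c'^{\,\eps}$ does not kill $c^\delta\zeta$.
\end{proof}

\subsection{Almost purity}\label{subsec:purity}
Let $S\subseteq A^+$ be the integral closure of $A$ in a finite Galois extension of $\Frac(A)$ that contains $R$, and let $G$ be the Galois group. Choose $0\neq g\in pA$ such that $S[1/g]$ is \'etale over $A[1/g]$. Put
\[
S_\infty=(S\otimes_AA_\infty)_\perfd,\qquad J=\ker\bigl(A_\infty\to(A_\infty/g)_\perfd\bigr).
\]
By \cite[Theorem~7.4]{BS22}, $A_\infty/J$ is the universal perfectoid $A_\infty$-algebra in which $g$ vanishes. The almost purity theorem \cite[Theorem~10.9]{BS22} says that $S_\infty$ is a perfectoid ring, and that for every $n$:
\begin{itemize}
\item $S_\infty/p^n$ is $J$-almost finite projective over $A_\infty/p^n$;
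\item the map $\Phi\colon S_\infty\otimes_{A_\infty}S_\infty/p^n\to\prod_{\sigma\in G}S_\infty/p^n$, $x\otimes y\mapsto(\sigma(x)y)_\sigma$, has kernel and cokernel killed by $J$.
\end{itemize}
For admissible $A'$, the universal property of $S_\infty$ gives an $A_\infty$-algebra map $\pi\colon S_\infty\to B$ extending $S\subseteq\Omega$.

If $A\subseteq T\subseteq S$ is a subring and $M$ is a $T$-module, we call an additive map $f\colon M\to\Omega/p^n$ \emph{$\sigma$-linear} if $f(rw)=\sigma(r)f(w)$ for all $r\in T$ and $w\in M$. The next lemma contains all that we use about perfectoid rings.

\begin{lemma}\label{lem:purity}
Let $A'$ be admissible and $n\ge1$.
\begin{enumerate}
\item For $j\in J$, multiplication by $j$ on $S_\infty/p^n$ factors $A_\infty$-linearly through a finite free $A_\infty/p^n$-module.
\item The ideal $J\cdot(\Omega/p^n)$ is generated by the elements $g^\eps$. In particular, it is idempotent.
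\item Let $T$ and $M$ be as above, and let $\lambda\colon S_\infty\otimes_TM\to A_\infty/p^n$ be $A_\infty$-linear. For every $\delta$, there are $\sigma$-linear maps $f_\sigma\colon M\to\Omega/p^n$ such that
\[
g^\delta\lambda(1\otimes w)=\sum_{\sigma\in G}f_\sigma(w)\qquad\text{for all }w\in M.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is almost finite projectivity; see \cite[Lemma~2.4.15]{GR03}.

(2) The $p$-adic completions of $B/JB=B\otimes_{A_\infty}A_\infty/J$ and of $B/(g^{1/p^\infty})$ are perfectoid \cite[Proposition~2.1.11]{CS24}. The first is therefore reduced, so every $g^\eps$ vanishes in it. The ideal $J$ vanishes in the second by the universal property. Now reduce modulo $p^n$.

(3) For $j,j'\in J$, define a map in the direction opposite to $\Phi$ by sending $y$ to $jx$, where $\Phi(x)=j'y$. This map is well defined and linear over $S_\infty\otimes_{A_\infty}S_\infty$, and its composite with $\Phi$ is $jj'$. Base change along $\pi$ in the second factor, and take $\Omega$-linear combinations. By (2), we obtain an $(S_\infty\otimes_{A_\infty}\Omega/p^n)$-linear map
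\[
\Psi\colon\prod_{\sigma\in G}\Omega/p^n\longrightarrow S_\infty\otimes_{A_\infty}\Omega/p^n\qquad\text{with }\Psi(1)=g^\delta.
\]
Let $e_\sigma$ be the standard idempotents of the product, and let $\lambda_\Omega$ be the base change of $\lambda$ to $\Omega/p^n$. Set $f_\sigma(w)=\lambda_\Omega(\Psi(e_\sigma)\otimes w)$. Since $(r\otimes1)e_\sigma=\sigma(r)e_\sigma$ for $r\in T$, this map is $\sigma$-linear. The formula follows from $\sum_\sigma e_\sigma=1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We first construct ideals of $R$ that compute the test ideals of all admissible base changes at once. Theorems~\ref{thmB} and~\ref{thmC} follow directly from this, and Theorem~\ref{thmA} follows by descent.

\subsection{Test ideals of pairs}

\begin{proposition}\label{prop:pairs}
For $h\in\cH$ and $k\ge1$, there is an ideal $\tau_{h,k}$ of $R$ containing $p^k$ such that
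\[
\tau_{h,k}R'=\tau(R',\Delta_h)+p^kR'\qquad\text{for every admissible }A'.
\]
\end{proposition}

\begin{proof}
Choose $S$ and $g$ as in Subsection~\ref{subsec:purity}, with $h\omega\subseteq S$. Let $n=k+n_0(A,\omega)$, with $n_0$ as in Lemma~\ref{lem:AR}. Let $\mu_i\colon A_\infty/p^n\to A/p^n$ be the coordinate functions of a basis.

For each $A_\infty$-linear map $\lambda\colon S_\infty\to A_\infty/p^n$ and each $i$, Lemma~\ref{lem:AR} gives $r_{\lambda,i}\in R$, unique modulo $p^k$, such that
\[
\mu_i\lambda(hw)\equiv\theta(r_{\lambda,i}w)\pmod{p^k}\qquad\text{for all }w\in\omega.
\]
Let $\tau_{h,k}$ be generated by $p^k$ and all the $r_{\lambda,i}$. Modulo $p^k$, the set of the $r_{\lambda,i}$ is stable under multiplication by $R$, since $\lambda$ can be replaced by $\lambda(r\,\cdot)$.

Now let $A'$ be admissible. Let $\eta\in W$ be killed by $p^k$, with lift $\tilde\eta\in\omega\otimes_AV_k$. Then $\tau_{h,k}\eta=0$ if and only if $\theta(r_{\lambda,i}\eta)=0$ for all $\lambda$ and $i$. Equivalently,
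\begin{equation}\label{eq:lambda}
\lambda(h\tilde\eta)=0\text{ in }A_\infty\otimes_AV_k\qquad\text{for all }\lambda.
\end{equation}

If \eqref{eq:lambda} holds, then $J$ kills $h\tilde\eta\in S_\infty\otimes_AV_k$ by Lemma~\ref{lem:purity}(1). Applying $\pi\circ\sigma$ and using Lemma~\ref{lem:purity}(2), we get $g^\eps\sigma(h\eta)=0$ for all $\eps$ and all $\sigma$.

Conversely, suppose that all the $\sigma(h\eta)$ are negligible. Apply Lemma~\ref{lem:purity}(3) with $T=M=S$. It shows that, for every $\lambda$ and $\delta$, the element $g^\delta\lambda(h\tilde\eta)\in H$ is an $\Omega$-linear combination of the $\sigma(h\eta)$. So it is negligible for every $\delta$, and \eqref{eq:lambda} follows from Lemma~\ref{lem:regular}.

By \eqref{eq:pair}, the ideals $\tau_{h,k}R'$ and $\tau(R',\Delta_h)+p^kR'$ annihilate the same submodule of $W$. They are equal by Matlis duality.
\end{proof}

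\subsection{Lifting anticanonical sections}
From now on, fix $S$ as in Subsection~\ref{subsec:purity}, and choose $0\ne g\in pA$ such that:
\begin{enumerate}
\item[(a)] $S[1/g]$ is \'etale over $A[1/g]$;
\item[(b)] $g\omega\subseteq R$, so that $g\in\cH$;
\item[(c)] there is $\varrho=\sum_ir_i\otimes r_i'\in R\otimes_AR$ with $\sum_ir_ir_i'=g$ and $(r\otimes1)\varrho=(1\otimes r)\varrho$ for all $r\in R$.
\end{enumerate}
For (c), clear denominators in the separability idempotent of $\Frac(R)/\Frac(A)$. Each condition persists when $g$ is replaced by a nonzero multiple, so such a $g$ exists.

\begin{proposition}\label{prop:lifting}
Given $\eps$ and $k\ge1$, there is an $n\ge k$ with the following property. For every admissible $A'$, every $\sigma\in\Gamma$ and every $\sigma$-linear map $f\colon\omega\to\Omega/p^n$, there are finitely many $h_i\in\cH$ and $b_i\in\Omega$ such that
\[
g^\eps f(w)\equiv\sum_ib_i\,\sigma(h_iw)\pmod{p^k\Omega}\qquad\text{for all }w\in\omega.
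\]
\end{proposition}

\begin{proof}
Write $g=p^ag'$ with $g'\notin pA$. Choose an integer $m$ with $2/m\le\eps$, and set
\[
k'=k+a,\qquad N=2m^2k',\qquad n=N+n_0(R,\omega^{\otimes m}).
\]
Let $z\in\Omega$ lift $f(1)$.

We first lift the $m$-th power of $f$. Regard $\Omega$ as an $R$-algebra through $\sigma$, and let $f^m\colon\omega^{\otimes m}\to\Omega/p^n$ be the $R$-linear map $w_1\otimes\dots\otimes w_m\mapsto\prod f(w_i)$. By (c), the map
\[
\Omega/p^n\longrightarrow R\otimes_A\Omega/p^n,\qquad b\longmapsto\sum_ir_i\otimes\sigma(r_i')b,
\]
is $R$-linear when $R$ acts on the left factor of the target. Its composite with the multiplication map back to $\Omega/p^n$ is $g$. Since $\Omega/p^n$ is flat over $A/p^n$, we have
\[
\Hom_R(\omega^{\otimes m},R\otimes_A\Omega/p^n)=\Hom_R(\omega^{\otimes m},R/p^n)\otimes_A\Omega.
\]
Hence $gf^m$ is an $\Omega$-linear combination of maps $\sigma\circ\varphi$ with $\varphi\in\Hom_R(\omega^{\otimes m},R/p^n)$. By Lemma~\ref{lem:AR}, each $\varphi$ agrees modulo $p^N$ with an element of $\fa_m$. Evaluating at $1\otimes\dots\otimes1$ gives
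\[
gz^m\in\bigl(p^N,\sigma(a_1),\dots,\sigma(a_L)\bigr)\Omega
\]
for some nonzero $a_1,\dots,a_L\in\fa_m$. We may assume $L\ge1$.

Next we take an $m$-th root of this relation. Put $y_0=p^{N/m}$, and $y_l=\sigma(a_l^{1/m})$ for $1\le l\le L$. Let $t=2mL$ and $I=(y_0^{1/t},\dots,y_L^{1/t})$. The element $g^{1/m}z$ is integral over $(y_0,\dots,y_L)$, hence over $I^t$. Apply Theorem~\ref{thm:heitmann} in a finite extension of $A'$ containing all the elements involved. It gives $g^{1/m}z\in I^{t-L}\Omega$. So $g^{1/m}z$ is an $\Omega$-linear combination of monomials
\[
y^\alpha=y_0^{\alpha_0}\cdots y_L^{\alpha_L},\qquad\alpha_l\ge0,\qquad\alpha_0+\dots+\alpha_L=1-\tfrac1{2m}.
\]
If $\alpha_0\ge\frac1{2m}$, then $y^\alpha\in p^{k'}\Omega$ by the choice of $N$. Otherwise $\beta=1-\alpha_1-\dots-\alpha_L$ lies between $0$ and $1/m$. In that case $g^{1/m}y^\alpha$ is a multiple of $\sigma(h)$, where
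\[
h=g^{\beta}\prod_{l=1}^La_l^{\alpha_l/m}\in\cH.
\]
As $2/m\le\eps$, we conclude that $g^\eps z\equiv\sum_ib_i\sigma(h_i)\pmod{p^{k'}\Omega}$ for some $h_i\in\cH$ and $b_i\in\Omega$.

It remains to pass from $1$ to an arbitrary $w\in\omega$. By (b) we have $gw\in R$, so $gf(w)=\sigma(gw)z$ in $\Omega/p^n$. Choosing a lift of $f(w)$ to $\Omega$, we get
\[
p^ag'\Bigl(g^\eps f(w)-\sum_ib_i\sigma(h_iw)\Bigr)\in p^{k+a}\Omega.
\]
We can cancel $p^a$ because $\Omega$ is a domain. The element $g'$ is a nonzerodivisor on $A/p^k$, since $A/p$ is a domain. By flatness it is a nonzerodivisor on $\Omega/p^k$, and the desired congruence follows.
\end{proof}

\subsection{Reduction to pairs}\label{subsec:formula}

\begin{proposition}\label{prop:detect}
Let $A'$ be admissible, let $D$ be a factor of $R'$, and let $\eta\in E_D\subseteq W$. The following are equivalent:
\begin{enumerate}
\item $\eta\in0^*_{E_D}$.
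\item $\sigma(h\eta)$ is negligible for all $h\in\cH$ and all $\sigma\in\Gamma$.
\item $g^\eps\otimes\eta=0$ in $D^+\otimes_DE_D$ for all $\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
The implication $(3)\Rightarrow(1)$ holds by definition. For $(1)\Rightarrow(2)$, we may assume that $\sigma$ selects $D$, as otherwise $\sigma(h\eta)=0$. Then $\sigma(h\eta)$ is the image of $1\otimes\eta$ under a $D^+$-linear map $D^+\otimes_DE_D\to H$.

Suppose that (3) fails. We will show that (2) fails. Choose $k$ with $p^k\eta=0$, and a lift $\tilde\eta\in\omega\otimes_AV_k$. Identify $D^+$ with $\Omega$ by some $\sigma_0$ that selects $D$. By Lemma~\ref{lem:purity}(2), there are $j_1,j_2,j_3\in J$ with $j_1j_2j_3\otimes\eta\neq0$ in $D^+\otimes_DE_D$. The map $\pi\circ\sigma_0$ then shows that
\begin{equation}\label{eq:nonzero}
j_1j_2j_3\otimes\eta\neq0\quad\text{in }S_\infty\otimes_RW.
\end{equation}
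By Lemma~\ref{lem:purity}(2) again, the image of $j_3$ in $\Omega/p^k$ is a multiple of $g^\eps$ for some $\eps$. Let $n$ be the integer that Proposition~\ref{prop:lifting} provides for $\eps$ and $k$. Put
\[
M=(S_\infty/p^n)\otimes_R\omega,\qquad\zeta=j_3\otimes\tilde\eta\in M\otimes_AV_n.
\]
Then $j_1j_2\zeta\neq0$ by \eqref{eq:nonzero}.

\smallskip
\noindent\emph{Claim. There is an $A_\infty$-linear map $\lambda\colon M\to A_\infty/p^n$ with $\lambda(\zeta)\neq0$ in $A_\infty\otimes_AV_n$.}
\smallskip

A presentation of $\omega$ gives $M=\coker(\phi\colon N_2\to N_1)$, where $N_1$ and $N_2$ are finite direct sums of copies of $S_\infty/p^n$. By Lemma~\ref{lem:purity}(1), multiplication by $j_i$ on $N_i$ factors as
\[
N_i\xrightarrow{\alpha_i}F_i\xrightarrow{\beta_i}N_i
\]
with $F_i$ finite free over $A_\infty/p^n$. Let $M'=\coker(\alpha_1\phi\beta_2)$, a finitely presented module. Then $j_2\alpha_1$ induces a map $u\colon M\to M'$, and $\beta_1$ induces a map $M'\to M$. Their composite is $j_1j_2$, so $u(\zeta)\neq0$.

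For large $e$, we have $M'=M_e\otimes_{A_e}A_\infty$ for a finite $A_e/p^n$-module $M_e$, and $u(\zeta)$ comes from a nonzero element $\zeta_e\in M_e\otimes_AV_n$. Because $A'_e$ is a complete regular local ring, $A_e\otimes_AV_n$ is the injective hull of the residue field of $A'_e/p^n$. The Matlis dual of $M_e\otimes_AV_n$ over this ring is therefore
\[
\Hom_{A'_e}(M_e\otimes_AA',A'_e/p^n)=\Hom_{A_e}(M_e,A_e/p^n)\otimes_AA'.
\]
So some $A_e$-linear map $\lambda_e\colon M_e\to A_e/p^n$ sends $\zeta_e$ to a nonzero element of $A_e\otimes_AV_n\subseteq A_\infty\otimes_AV_n$. Composing its base change with $u$ proves the claim.

\smallskip
By Lemma~\ref{lem:regular}, there is a $\delta$ such that $g^\delta\lambda(\zeta)\in H$ is not negligible. Lemma~\ref{lem:purity}(3), applied to the $R$-module $\omega$, gives $\sigma$-linear maps $f_\sigma\colon\omega\to\Omega/p^n$ with
\[
g^\delta\lambda(\zeta)=\sum_{\sigma\in G}j_3f_\sigma(\tilde\eta)\qquad\text{in }H.
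\]
Hence $j_3f_\sigma(\tilde\eta)$ is not negligible for some $\sigma$. Since $p^k$ kills $\tilde\eta$, neither is $g^\eps f_\sigma(\tilde\eta)$. Extend $\sigma$ to an element of $\Gamma$. By Proposition~\ref{prop:lifting}, $g^\eps f_\sigma(\tilde\eta)=\sum_ib_i\sigma(h_i\eta)$ with $h_i\in\cH$. So some $\sigma(h_i\eta)$ is not negligible.
\end{proof}

\begin{theorem}\label{thm:core}
In Setup~\ref{setup}, put $\tau_k=\sum_{h\in\cH}\tau_{h,k}$. For every admissible $A'$ and every $k\ge1$,
\[
\tau(R')=\sum_{h\in\cH}\tau(R',\Delta_h)\qquad\text{and}\qquad\tau_kR'=\tau(R')+p^kR'.
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:detect} and \eqref{eq:pair}, the submodule of $W$ annihilated by $\sum_h\tau(R',\Delta_h)$ is $\bigoplus_D0^*_{E_D}$. Matlis duality gives the first equality. The second then follows from Proposition~\ref{prop:pairs}.
\end{proof}

\subsection{Regular ascent}
Let $D$ be a complete normal local domain of mixed characteristic with $F$-finite residue field $\kappa$. By Cohen's structure theorem, $D$ is a finite extension of a power series ring $A$ over a Cohen ring of $\kappa$. The ring $A/p$ has a finite $p$-basis. So $A\subseteq D$ is as in Setup~\ref{setup}, and $A'=A$ is admissible.

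\begin{proof}[Proof of Theorem~\ref{thmB}]
The map $D\to D'$ is formally smooth for the adic topologies, hence regular by \cite{And74}. So $D'$ is normal.

Let $F$ be the closed fiber. By \cite[19.7.1 and 19.7.2]{EGA}, there is a complete local $A$-algebra $A'$, flat and formally smooth over $A$, with closed fiber $F$. Formal smoothness lifts the identity of $F$ to a $D$-algebra map $D\otimes_AA'\to D'$. This map is an isomorphism, because both rings are complete and flat over $D$ and have the same closed fiber.

The map $A_e\to A'_e$ is flat and local, with regular source and regular closed fiber $F\otimes_\kappa\kappa^{1/p^e}$. So $A'_e$ is regular, and $A'$ is admissible. Theorem~\ref{thm:core}, applied to $A'$ and to $A$, gives
\[
\tau(D')+p^kD'=\tau_kD'=\tau(D)D'+p^kD'
\]
for all $k$. We conclude by Krull's intersection theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
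As $D$ is local, the divisors $\Delta$ in the statement are exactly the $\Delta_h$. The formula is therefore Theorem~\ref{thm:core} for $A'=A$.

If $Q$ is a prime of $A$ containing $p$, then $\widehat{A_Q}$ is admissible. Indeed, $\widehat{A_Q}\otimes_AA_e$ is a completion of a localization of the regular ring $A_e$. Also, $D\otimes_A\widehat{A_Q}$ is the product of the rings $\widehat{D_P}$ with $P$ over $Q$, and these are normal because $D$ is excellent. Now apply Proposition~\ref{prop:pairs} to $A$, to $\widehat{A_Q}$, and to the ring $A'$ of the previous proof. Krull's intersection theorem gives the remaining assertions.
\end{proof}

\subsection{Localization and openness}
A ring as in Theorem~\ref{thmA} need not be finite over a regular ring. The next lemma shows that it becomes so after completing along a dense open part of any subvariety of $V(p)$.

\begin{lemma}\label{lem:tube}
Let $R$ be as in Theorem~\ref{thmA}, let $\fq\in V(p)$, and let $k\ge1$. There are an element $f\notin\fq$ and an ideal $\fb$ of the $\fq$-adic completion $C$ of $R_f$ such that
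\[
\fb\,\widehat{C_{P'}}=\bigl(\tau(\widehat{R_P})+(p^k)\bigr)\widehat{C_{P'}}
\]
for every prime $P'$ of $C$ containing $p$, where $P$ is the contraction of $P'$ to $R$.
\end{lemma}

\begin{proof}
Choose $x_2,\dots,x_c\in\fq$ such that $p,x_2,\dots,x_c$ is a system of parameters of $R_\fq$. Choose $f\notin\fq$ so that these elements generate $\fq R_f$ up to radical, and so that the $F$-finite domain $T=R_f/\fq R_f$ is regular and has a $p$-basis.

The map $R_f\to C$ is regular because $R$ is a $G$-ring \cite[Tag~0AH2]{Sta}. Thus $C$ is normal. Its spectrum is connected since $C/\fq C=T$, so $C$ is a domain.

The cotangent complex of $T$ over $\mathbb{F}_p$ is a free module in degree $0$. Hence there is a $p$-adically complete, $p$-torsion free ring $\widetilde T$ with $\widetilde T/p=T$, and each $\widetilde T/p^n$ is formally smooth over $\mathbb{Z}/p^n$. Lift the map $\widetilde T\to C/\fq C$ successively to the rings $C/\fq^nC$. Together with the $x_i$, this gives a map
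\[
A\coloneqq\widetilde T[[x_2,\dots,x_c]]\longrightarrow C.
\]
This map is finite, since $C$ is $(p,x_2,\dots,x_c)$-adically complete and is finite over $T$ modulo that ideal. It is injective, since $A$ is a domain and the height $c$ prime $\fq C$ lies over a height $c$ prime of $A$. The ring $A/p=T[[x_2,\dots,x_c]]$ is a regular domain with a finite $p$-basis. So $A\subseteq C$ is as in Setup~\ref{setup}.

For $P'$ and $P$ as in the statement, Theorem~\ref{thmB} applies to $\widehat{R_P}\to\widehat{C_{P'}}$. It shows that $\widehat{C_{P'}}$ is normal, with test ideal $\tau(\widehat{R_P})\widehat{C_{P'}}$. In particular, $\widehat{A_Q}$ is admissible for every prime $Q$ of $A$ containing $p$. We may now take $\fb$ to be the ideal $\tau_k$ of Theorem~\ref{thm:core}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Fix $k\ge1$. For $P\in V(p)$, put
\[
\widehat I(P)=\tau(\widehat{R_P})+p^k\widehat{R_P},\qquad I(P)=\widehat I(P)\cap R_P.
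\]
We will show that the ideals $\widehat I(P)$ are all extended from a single ideal of $R$.

Apply Lemma~\ref{lem:tube} to the local ring $R_P$ and its maximal ideal. Then $C=\widehat{R_P}$, and necessarily $\fb=\widehat I(P)$. Hence, for any prime $P'$ of $C=\widehat{R_P}$ that contains $p$ and contracts to $P_0\subseteq P$,
\begin{equation}\label{eq:compatible}
\widehat I(P)\,\widehat{C_{P'}}=\widehat I(P_0)\,\widehat{C_{P'}}.
\end{equation}

Let $\Sigma$ be the set of $P\in V(p)$ such that the maximal ideal of $\widehat{R_P}$ is an associated prime of $\widehat I(P)$. Given $\fq\in V(p)$, take $f$, $C$ and $\fb$ from Lemma~\ref{lem:tube}. If $P\supseteq\fq$ and $f\notin P$, then $\widehat{C_{PC}}=\widehat{R_P}$. Such a $P$ lies in $\Sigma$ only if $PC$ is an associated prime of $\fb$. Thus every irreducible closed subset of $V(p)$ has a dense open subset that meets $\Sigma$ in a finite set. By Noetherian induction, $\Sigma$ is finite.

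Call $P$ \emph{good} if $\widehat I(P)=I(P)\widehat{R_P}$. If $P_0\subseteq P$ are both good, then \eqref{eq:compatible} and faithful flatness give $I(P)R_{P_0}=I(P_0)$. Let $U$ be a set of good primes that is stable under generization in $V(p)$. For $P_0\in U$, let $\fc(P_0)$ be the preimage of $I(P_0)$ in $R$, and let $I_U$ be the finite intersection of the $\fc(P_0)$ with $P_0\in\Sigma\cap U$. We claim that
\begin{equation}\label{eq:glue}
I_UR_P=I(P)\qquad\text{for all }P\in U.
\end{equation}
The inclusion $I(P)\subseteq\fc(P_0)R_P$ can be checked at the associated primes $P_1$ of $\fc(P_0)R_P$. Such a prime contains $p$ and is contained in both $P$ and $P_0$, so both ideals localize to $I(P_1)$. This gives $I(P)\subseteq I_UR_P$. The reverse inclusion can be checked at the associated primes of $I(P)$. These lie in $\Sigma\cap U$, where the inclusion is clear. This proves \eqref{eq:glue}.

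We now show by induction on the height that every $P\in V(p)$ is good. Let $U$ be the set of primes in $V(p)$ strictly contained in $P$. By \eqref{eq:compatible} and \eqref{eq:glue}, the ideals $I_U\widehat{R_P}$ and $\widehat I(P)$ agree at every nonmaximal prime containing $p$. They agree at the other primes too, since both contain $p^k$. So they have the same saturation with respect to the maximal ideal, namely $I^{\mathrm{sat}}\widehat{R_P}$, where $I^{\mathrm{sat}}=(I_UR_P:P^\infty)$. It follows that, for some $t$,
\[
P^tI^{\mathrm{sat}}\widehat{R_P}\subseteq\widehat I(P)\subseteq I^{\mathrm{sat}}\widehat{R_P}.
\]
The module $I^{\mathrm{sat}}/P^tI^{\mathrm{sat}}$ has finite length, so it is unchanged by completion. Hence $\widehat I(P)$ is extended from $R_P$, and $P$ is good.

Taking $U=V(p)$ in \eqref{eq:glue}, we obtain an ideal $I_k$ of $R$ that contains $p^k$ and satisfies $I_k\widehat{R_P}=\tau(\widehat{R_P})+p^k\widehat{R_P}$ for all $P\in V(p)$. Checking locally shows that $I_{k+1}+p^kR=I_k$. So $\tau\coloneqq\varprojlim_kI_k/p^kR$ is an ideal of the $p$-adic completion of $R$, and it maps onto each $I_k/p^kR$. The ideals $\tau\widehat{R_P}$ and $\tau(\widehat{R_P})$ agree modulo every power of $p$. They are equal by Krull's intersection theorem.

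If $R$ is complete local, then taking $P$ to be the maximal ideal gives $\tau=\tau(R)$, which proves (1). For (2), the locus in question is $V(p)\setminus V(I_1)$.
\end{proof}

\begin{corollary}\label{cor:splinter}
Let $R$ be a $\mathbb{Z}_{(p)}$-algebra as in Theorem~\ref{thmA}, and let $P\in V(p)$ be such that $\widehat{R_P}$ is strongly $+$-regular. Then there is an $f\notin P$ such that $R_f$ is a splinter, and so is every Noetherian ring $T$ that admits a regular map $R_f\to T$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thmA}, we can choose $f$ so that the completions of $R_f$ at all primes containing $p$ are strongly $+$-regular. By Theorem~\ref{thmB}, the same holds for $T$. So the local rings of $T$ at these primes are splinters. The remaining local rings of $T$ are normal $\mathbb{Q}$-algebras, which are splinters by the trace argument. Finally, the splinter condition is local \cite[Lemma~2.1.3]{DT19}.
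\end{proof}

\section{Some open questions}\label{sec:questions}

Question~2 of \cite{DT19} asks whether the splinter locus of every excellent ring is open. The following simple example shows that the residue characteristics must be restricted, because in characteristic $0$ the splinter condition is merely normality.

\begin{example}\label{ex:Z}
Let $R=\mathbb{Z}[x,y,z]/(z^4-x^4-y^4)$ and $\fq=(x,y,z)$. The ring $R_\fq$ is a normal $\mathbb{Q}$-algebra, hence a splinter. Every other point of $V(\fq)\cong\Spec(\mathbb{Z})$ has the form $P=(\ell,x,y,z)$ for a prime number $\ell$. Put $I=(\ell,x,y)R_P$. Since $z^3$ is integral over $I^3$, Theorem~\ref{thm:heitmann} for the prime $\ell$ gives $z^3\in I(R_P)^+$. However, $z^3$ is nonzero in $R_P/I=\mathbb{F}_\ell[z]/(z^4)$. So $R_P$ is not a splinter. The splinter locus thus meets $V(\fq)$ only in its generic point, and it is neither open nor constructible.
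\end{example}

\noindent\textbf{Question 1:} Is the splinter locus of an excellent $\mathbb{Z}_{(p)}$-algebra open?

\smallskip
Our proof uses almost purity, which does not distinguish a negligible element from zero. It therefore says nothing about a splinter $D$ for which the socle of $E_D$ is negligible in $D^+\otimes_DE_D$.

\medskip
\noindent\textbf{Question 2:} Do Theorems~\ref{thmA} and~\ref{thmB} hold for excellent rings without the $F$-finiteness hypothesis?

\smallskip
We used this hypothesis to construct a perfectoid cover $A_\infty$ that is built from finite extensions and is free modulo each power of $p$.

\medskip
\noindent\textbf{Question 3:} For $D$ complete local and $K_D+\Delta$ $\mathbb{Q}$-Cartier, is $\tau(D,\Delta)[1/p]$ the multiplier ideal of $(D[1/p],\Delta)$?

\smallskip
For pairs of finite type over a discrete valuation ring, the corresponding statement is proved in \cite{BMP+24}.

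\end{document}
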